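# Fully Dynamic Maximal Matching in Subpolynomial Time Against an Adaptive Adversary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We maintain a maximal matching of a fully dynamic $n$-vertex graph in $n^{O(1/\log\log n)}$ amortized update time against an adaptive adversary. The best previous bound was $n^{1/2+o(1)}$. Our bound holds even if the adversary knows all random bits in advance, so it also gives a deterministic algorithm with an advice string that depends only on $n$. The main new ingredient is a dynamic version of the absorbing method from extremal combinatorics.

## 1. Introduction

Arar, Chechik, Cohen, Stein and Wajc [1] maintained $(2+\epsilon)$-approximate matchings by randomly rounding a dynamic fractional matching. They asked whether the rounding can be made deterministic, and whether a *maximal* matching can be maintained as quickly.

Each question has since been answered separately. Approximation $2+\epsilon$ is possible in polylogarithmic time against an adaptive adversary, and deterministically [2, 3, 4]. Against an *oblivious* adversary, a maximal matching can be maintained in logarithmic or constant amortized time [5, 6], and in polylogarithmic worst-case time [7].

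Maximal matching against an *adaptive* adversary has remained much slower.

| Update time | Type | Reference |
|---|---|---|
| $O(\sqrt m)$ worst case | deterministic | Neiman, Solomon [8] |
| $\tilde O(n^{8/9})$ amortized | deterministic | Bernstein, Bhattacharya, Kiss, Saranurak [9] |
| $\tilde O(n^{3/4})$ amortized | randomized | [9] |
| $n^{1/2+o(1)}$ amortized | deterministic | Chuzhoy, Khanna, Song [10] |

To our knowledge, the last bound is the best known against an adaptive adversary, even with randomization. For maximal independent set, a polynomial gap between the two adversaries is conditionally unavoidable [11]. We show that maximal matching has no such gap.

**Theorem 1.** *There is an algorithm that explicitly maintains a maximal matching of an initially empty $n$-vertex graph under edge insertions and deletions. It is deterministic apart from a string $r$ of $n^{2+o(1)}$ random bits, which can be generated on demand, and it is correct for every $r$. With probability $1-n^{-\omega(1)}$ over $r$, simultaneously for every $t$ and every sequence of $t$ updates, its total running time is*
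$$(n+t)\cdot n^{O(1/\log\log n)}.$$

The theorem thus covers adversaries that see the matching, the memory, and all future random bits. Fixing a good $r$ gives a non-uniform deterministic algorithm with the same bound. We do not obtain a uniform deterministic algorithm, a worst-case bound, or polylogarithmic time.

### Overview

Rounding a fractional matching leaves a small fraction of the nearly saturated vertices unmatched. The adversary can change this set at every step, and we cannot afford to list the edges inside it.

We avoid listing them by embedding *absorbers* in the dense parts of the graph. An absorber is a pre-matched gadget with two sides. It can be rearranged to cover two unmatched vertices from opposite sides, whether or not they are adjacent (Section 3).

An absorber can take only a sparse set of unmatched vertices. So each edge needs either one endpoint that is always matched or two endpoints that are rarely unmatched. We achieve this for all edges outside a subgraph of much smaller degree. We then recurse on that subgraph with the leftover vertex capacities (Section 4).

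This structure is fractional and deterministic. We round it with independent coins. Every property we need from the coins is a local test, and resampling keeps all tests satisfied (Sections 5 and 6). Section 7 extracts the matching.

**Borrowed ideas.** Absorption is due to Rödl, Ruciński and Szemerédi [12], and template-based absorbers to Montgomery [13]. Section 4 uses the logarithmic method [14] and a capacitated form of the edge-degree constrained subgraph of Bernstein and Stein [15], which [9] first applied to maximal matching. Lemmas 2 and 3 are in the spirit of expander routing [16] and prunable routers [17]. Lemma 6 is a simple case of dynamic Moser–Tardos resampling [18, 19, 20]. The alternating random walk follows Goel, Kapralov and Khanna [21]. We prove the versions we need.

## 2. Parameters and tools

Logarithms are binary, $n$ is sufficiently large, and "w.h.p." means with probability $1-n^{-\omega(1)}$. Put
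$$\Gamma=2^{\lceil\log^{0.96}n\rceil},\qquad k=2^{\lceil\sqrt{\log n}\rceil},\qquad L=\Big\lfloor\frac{\log\log n}{1000}\Big\rfloor,$$
$$P=\Gamma^{100^L},\qquad \varepsilon=1/P,\qquad K=2^{\lceil(\log n)/L\rceil}.$$
These scales satisfy
$$2^{O(\sqrt{\log n})}=\Gamma^{o(1)},\qquad P^{O(L)}=K^{o(1)},\qquad K=n^{O(1/\log\log n)}.$$
Our goal is amortized time $K^{O(1)}$.

After every $n^2$ updates we restart with the same $r$ and reinsert the current edges. We may therefore assume $t\le 2n^2$. Weights and probabilities are stored with $C\log n$ bits for a large constant $C$. The resulting errors are far below the slack in our estimates, and we ignore them.

Besides Chernoff bounds and the standard mixing bound for expanders, we use three results.

**Fact A** (Li and Saranurak [22], with their trade-off parameter set to $\lceil\log^{1/5}n\rceil$). *Given an $m$-edge graph without isolated vertices, demands $1\le\mu(v)\le 2n$, and $\eta\ge1/\mathrm{polylog}\,n$, a deterministic algorithm partitions the vertices in time $m\Gamma^{o(1)}$. At most $\eta\mu(V)$ edges join different parts. For some $\phi=\Gamma^{-o(1)}$, every part $X$ and every $S\subseteq X$ satisfy*
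$$e(S,X\setminus S)\ge\phi\min\{\mu(S),\mu(X\setminus S)\}.$$

**Fact B** (Kyng, Meierhans and Probst Gutenberg [23], Theorem 1.2 with path reporting). *For some $\gamma=\Gamma^{o(1)}$, a deterministic data structure supports polynomially many edge insertions and deletions in a graph with $m\le n^2$ edges. It returns distance estimates in $[\mathrm{dist},\gamma\,\mathrm{dist}]$ and paths of length at most $\gamma\,\mathrm{dist}$. It takes $\Gamma^{o(1)}$ time per initial edge, update, query and reported edge.*

The overheads in [23] are $\exp(O(\log^{20/21}m\log\log m))$, which is $\Gamma^{o(1)}$.

**Fact C** (Kim and Vu [24]). *Let $Y$ be a multilinear polynomial of bounded degree, with nonnegative coefficients, in $n^{O(1)}$ independent $0/1$ variables. Let $E'=\max_{I\ne\emptyset}\mathbb E[\partial_IY]$ and $E=\max\{\mathbb EY,E'\}$. Then w.h.p. $|Y-\mathbb EY|\le\sqrt{EE'}\,\mathrm{polylog}\,n$.*

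## 3. Absorbers

### 3.1 Spread-out paths in an expander

**Lemma 2.** *Let $X$ have $m$ edges, conductance at least $\phi$, and degrees in $[P^3,\Delta]$. Suppose some pairs of distinct vertices request $D\ge P$ paths each, and every $v$ is an end of at most $\deg_X(v)$ requested paths. In deterministic time $m(\Delta/D)P^{O(1)}$ we can find the paths, simple but not necessarily distinct, so that for some $\ell=\Gamma^{o(1)}$:*

- *each path has at most $\ell$ vertices;*
- *each edge lies on at most $\ell$ paths;*
- *each vertex is interior to at most $2D/P$ paths of any one pair.*

*Proof.* Choose $\lambda=O(\phi^{-2}\log n)$ so that $\lambda$-step lazy random walks from any two vertices can be coupled to end at the same vertex with probability at least $0.9$. Let $\ell_1=2\gamma^2\lambda$.

We work in rounds, each starting with a fresh copy of $X$ in Fact B. Within a round, take the pairs in turn. A vertex is *full* for the current pair if it is interior to at least $D/P$ of the pair's paths found so far, over all rounds. There are at most $\ell_1P$ full vertices. Their edges are deleted during this pair's turn.

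While the pair needs paths and its distance estimate is at most $2\gamma\lambda$, take the reported path and make it simple. It has length at most $\ell_1$. Delete its edges for the rest of the round.

Suppose a round finds $f$ paths, using an edge set $F$, and leaves $b$ paths missing. For each missing path, run the coupled walks from its ends. If they end at the same vertex, they form a walk of length at most $2\lambda$, which must meet $F$ or a full vertex. They meet a full vertex with probability at most $2\lambda\ell_1P/P^3=o(1)$. So they use $F$ with probability at least $1/2$.

The total starting measure of all these walks is at most the degree measure, which is stationary. Hence each edge is traversed at most once per step in expectation. This gives
$$b/2\le\lambda|F|\le\lambda\ell_1f.$$
Thus $O(\lambda\ell_1\log n)$ rounds suffice, and this also bounds the edge congestion. There are at most $m/D$ pairs, and each causes $O(\ell_1P\Delta)$ temporary edge updates per round. The time bound follows. ∎

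### 3.2 A routing template

The elements of $[k]^h$, where $1\le h\le\sqrt{\log n}$, are called *cells*. Two cells are *close* if they differ in at most one coordinate. Each cell is close to at most $kh$ cells, including itself. A *block of height $i$* consists of the $k^i$ cells with a given prefix of length $h-i$.

Cells may be killed from outside. Whenever more than a tenth of a block is dead, we *wipe* the block by killing its remaining cells.

**Lemma 3.**

*(a) The number of dead cells is at most $10^h$ times the number killed from outside.*

*(b) Suppose pairs of live cells are requested and withdrawn online, and each cell occurs at most $\log^2n$ times as an end of a current request. We can maintain a walk through live cells for each request, with consecutive cells close, so that each cell is visited $\Gamma^{o(1)}$ times in total. The time is $\Gamma^{o(1)}$ per initial cell, request, withdrawal and death.*

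*Proof.* (a) Let $d_i$ count the cells killed from outside or by wipes of height at most $i$. When a block of height $i$ is wiped, no larger block containing it has been wiped. So more than a tenth of it is counted in $d_{i-1}$. Hence $d_i\le10d_{i-1}$.

(b) Original requests have height $h$. A request of height $i$ has both ends in one block of height $i$. We ensure that each cell occurs at most $\tau_i=11^{h-i}\lceil\log^2n\rceil$ times as an end of such a request.

If both ends lie in the same sub-block of height $i-1$, pass the request down. Otherwise the ends $\alpha,\alpha'$ lie in different sub-blocks $S,S'$. The close pairs in $S\times S'$ form a perfect matching. Choose one of these pairs $(\delta,\delta')$ as *portals*, such that both cells are live and currently serve as portals at height $i$ fewer than $10\tau_i$ times. Pass down $(\alpha,\delta)$ and $(\delta',\alpha')$.

Such a pair exists. There are at most $\tau_i|S|$ portal uses in $S$, so at most a tenth of $S$ is overused. At most a tenth is dead, and the same holds for $S'$. The bound $\tau_{i-1}=11\tau_i$ is preserved.

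The requests of height $0$ are the visits of the walks. So each cell has at most $\tau_0$ visits, and each walk has at most $2^h$. We keep a list of eligible portal pairs for every two sibling blocks, and a cell appears in at most $kh$ lists. When a cell dies, we withdraw the requests routed through it and reissue those that remain valid. ∎

### 3.3 Covering edges by absorbers

For this subsection and Lemma 5, fix
$$\Delta\ge K^2,\qquad \Delta'=\Delta/K,\qquad \Gamma^{100}\le R\le P^{1/100},$$
and vertex *capacities* $c_v\in[P^{-1/5},1]$.

An **absorber** has two disjoint vertex sets $A$ and $B$, its *sides*. Their vertices are its *members*. The sides are partitioned into parts $A_\alpha,B_\alpha$ indexed by cells $\alpha\in[k]^h$. Write $\sigma(v)$ for the size of the part containing $v$. We require $\Gamma^2\le\sigma(v)\le\sqrt P$. An absorber carries two kinds of weighted objects.

- Every pair $(a,b)\in A_\alpha\times B_\alpha$ is a **switch**, of weight $\Gamma/(\sigma(a)\sigma(b))$. A switch need not be an edge.
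- Every pair $(a,b)\in A_\alpha\times B_{\alpha'}$ with $\alpha,\alpha'$ close has a **bundle** of $D$ paths from $a$ to $b$, where $D$ depends only on the absorber. The paths have odd length and at most $\ell$ vertices. No vertex is interior to more than $2D/P$ of them. Each has weight $\omega_{ab}/D$, where
$$\omega_{ab}=\frac{2\Gamma^3}{\sigma(a)\sigma(b)}\in[1/P,1].$$

The absorber's **load** on a vertex $v$ is the total weight of the switches containing $v$ and of the paths with $v$ in their interior.

**Lemma 4.** *Given $m$ edges of maximum degree at most $\Delta$, in deterministic time $mK^{O(1)}$ we can find a subset of at least $m/\mathrm{polylog}\,n$ of them, called a* pack, *of one of three kinds.*

- ***Light.*** *Its maximum degree is at most $\Delta'/\Gamma$.*
- ***Star.*** *Its edges are directed from centres to leaves and have a common weight, at most $P^{O(1)}/\Delta'$. Each centre $u$ has out-weight in $[2R^{-15}c_u,R^{-14}]$. Each leaf $v$ has in-weight at most $\Gamma^{o(1)}R^{-20}c_v$.*
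- ***Absorbing.*** *It is a vertex-disjoint union of bipartite graphs $X$. Each $X$ contains an absorber with the same sides as $X$ and with $D\ge\Delta'/P^{O(1)}$. The degrees of $X$ lie in $[D,DP^{O(1)}]$, and each edge lies on at most $\ell$ paths. Each member $v$ has $\sigma(v)\le\Gamma R^{15}/c_v$ and load at most $\Gamma^{3+o(1)}R^{-10}c_v$.*

*Proof.* Greedily find a cut containing half the edges. Classify the non-isolated vertices by their side of the cut, their degree rounded up to a power of two, and their capacity rounded down to a power of two. Some two classes $A_0,B_0$ on opposite sides have $m'\ge m/\mathrm{polylog}\,n$ edges between them. Keep only these edges.

Let $d_A,c_A,d_B,c_B$ be the rounded values. Then $|A_0|d_A+|B_0|d_B\le4m$. By symmetry, assume $d_A/c_A\ge d_B/c_B$. If $d_A,d_B\le\Delta'/\Gamma$, we have a light pack. Otherwise $d_A\ge\Delta'/P$, and there are two cases.

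*Case 1: $d_A/c_A\ge R^5d_B/c_B$.* Let $\tau=m'/(2|A_0|)\ge d_A/\mathrm{polylog}\,n$. The centres are the vertices of $A_0$ with at least $\tau$ edges. Together they have at least $m'/2$ edges. Give each of these edges weight $4R^{-15}c_A/\tau$. The out-weight bounds are immediate. The in-weight of a leaf is at most
$$4R^{-15}c_Ad_B/\tau\le R^{-20}c_B\,\mathrm{polylog}\,n.$$

*Case 2: $d_A/c_A<R^5d_B/c_B$.* Now also $d_B\ge\Delta'/P^2$. Drop isolated vertices and apply Fact A with $\mu=d_A$ on $A_0$ and $\mu=d_B$ on $B_0$, cutting at most $m'/2$ edges. Let $X$ be a part with at least two vertices. Let it have sides $A,B$ and $m_X$ edges.

All degrees in $X$ are at least $\phi\min\{d_A,d_B\}\ge2$, so each side has at least two vertices. Singleton cuts then give $\phi\mu(v)\le\deg_X(v)\le\mu(v)$. Hence $X$ has conductance at least $\phi$, and
$$\phi|A|d_A\le m_X\le|A|d_A,\qquad \phi|B|d_B\le m_X\le|B|d_B.$$
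So $|A|c_A$ and $|B|c_B$ are within a factor $R^5/\phi$ of each other. Both are at least $K/P^{O(1)}$.

Let $N=k^h$ be the largest power of $k$ not exceeding $R^{-10}\min\{|A|c_A,|B|c_B\}$. Split each side as evenly as possible into $N$ parts. We have
$$R^{10}/c_A\le|A|/N\le kR^{15}/(\phi c_A),$$
and likewise for $B$. This gives the bounds on $\sigma$. Set
$$D=\left\lfloor\frac{\phi m_XN}{2kh|A||B|}\right\rfloor\ge\frac{\max\{d_A,d_B\}}{P^{O(1)}}.$$
A vertex $a\in A$ is an end of at most $2kh|B|/N$ bundles. It is therefore an end of at most $\phi m_X/|A|\le\deg_X(a)$ paths. The same holds in $B$, so Lemma 2 supplies the bundles. The paths have odd length because $X$ is bipartite.

Each path has weight at most $\Gamma^{3+o(1)}N/m_X$, and a vertex $v\in A$ lies on at most $\ell d_A$ paths. Its load from paths is therefore at most
$$\Gamma^{3+o(1)}N/|A|\le\Gamma^{3+o(1)}R^{-10}c_v.$$
Its load from switches is $\Gamma/\sigma(v)\le2\Gamma R^{-10}c_v$. The side $B$ is symmetric. ∎

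## 4. The fractional structure

For edge weights $x$, write $x(v)=\sum_ux_{uv}$. For arc weights $z$, write $z^{\rm out}(v)$ and $z^{\rm in}(v)$ for the total weight leaving and entering $v$.

Consider a dynamic graph with degree bound $\Delta$ and dynamic capacities. Its *cost* is the number of edge updates plus $\Delta$ times the number of capacity changes.

**Lemma 5 (one layer).** *Let $(G,c)$ be initially empty, with degree bound $\Delta$ and cost $T\le n^3$. After $\tilde O(n)$ initialization, in deterministic total time $TK^{O(1)}$ we can maintain:*

- *a subgraph $G'$ with degree bound $\Delta'$ and capacities $c'$, of cost $TP^{O(1)}$;*
- *weights $x$ on edges of $G$ and weights $z$ on oriented edges of $G$, each at most $P^{O(1)}/\Delta'$;*
- *a family of absorbers in $G$, restricted to their live cells, in which every bundle retains at least half its paths and every vertex is a member of $\Gamma^{o(1)}$ absorbers.*

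*With $q_v$ denoting the total absorber load on $v$, the following hold.*

1. *$c'_v=c_v-q_v-x(v)\pm2\varepsilon$, and $\Omega(R^{-18})c_v\le c'_v\le c_v$.*
2. *$q_v\le\Gamma^4R^{-10}c_v$, $\ z^{\rm in}(v)=O(c'_v/R)$, and $z^{\rm out}(v)\le1/R$.*
3. *Every edge $uv\in G\setminus G'$ either has an endpoint with $z^{\rm out}\ge3c'$, or joins opposite sides of an absorber in which $c'_u\sigma(u)\le1/4$ and $c'_v\sigma(v)\le1/4$.*

*Proof.* **Step 1: packs.** Every edge is *owned* by one pack. Repeating Lemma 4 splits any edge set into $\mathrm{polylog}\,n$ packs. We keep the packs in levels, as in a binary counter. At insertion number $i$, let $2^b$ be the largest power of two dividing $i$. Discard the packs at levels below $b$, and build level $b$ from the edges they owned and the new edge.

There are always $\mathrm{polylog}\,n$ packs. The constructions process $O(\log n)$ edges per insertion, amortized. We simulate a change of $c_v$ by deleting all edges at $v$, changing $c_v$, and inserting them again. This gives $O(T)$ edge updates.

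When an edge is deleted, remove it from its owner and remove all paths through it from all absorbers. Then apply two rules.

- If a star centre has lost half of its original edges in a pack, remove its other edges from that pack and reinsert them.
- If a bundle has fewer than $D/2$ paths, kill the cell of one of its ends and wipe blocks as in Section 3.2. Vertices of dead cells stop being members. Discard their switches and bundles, and reinsert their incident edges owned by this pack.

Paths of surviving bundles may still pass through former members and reinserted edges. Thus reinsertions never trigger these rules. Also, when $c_v$ changes, $v$ has lost its role in every existing pack. So the bounds of Lemma 4 hold for the current capacities, except that a centre's out-weight may have halved.

A deletion removes $\Gamma^{o(1)}$ paths. By Lemma 3(a), every $D/2$ paths removed from an absorber account for at most $10^h$ dead cells. Each dead cell releases $DP^{O(1)}$ edges. Star reinsertions are paid for directly by deletions. So there are $TP^{O(1)}$ insertions in total.

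Since degrees in absorbing packs are at least $\Delta'/P^{O(1)}$, all absorbers ever built have $TP^{O(1)}/\Delta'$ members in total. An absorber's load on a vertex starts below $1$ and only decreases. Hence the total variation of $q$, summed over vertices, is $TP^{O(1)}/\Delta'$. The bound on $q_v$ in item 2 follows from Lemma 4.

**Step 2: a degree-balanced subgraph.** A *lazy copy* of a quantity $\xi$ is a value kept in $[\xi-\varepsilon,\xi]$ and reset to the midpoint whenever it leaves this interval. It is reset at most $2/\varepsilon$ times per unit of variation of $\xi$.

Let $\hat c_v$ be a lazy copy of $c_v-q_v$. Then $c_v/2\le\hat c_v\le c_v$, and these copies change $TP^{O(1)}/\Delta'$ times in total. Let $\beta=\Delta'/10$. We maintain a subgraph $H\subseteq G$. Put
$$y_v=\frac{\deg_H(v)}{\beta\hat c_v},$$
and let $\hat y_v$ be a lazy copy of $y_v$. Apply the following rules as long as possible:

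- add an edge $uv\in G\setminus H$ if $\hat y_u+\hat y_v<2-3\varepsilon$;
- remove an edge $uv\in H$ if $\hat y_u+\hat y_v>2+\varepsilon$.

Just before $\hat c_v$ changes, remove all edges at $v$ from $H$. Then $y_v\le3$ at all times. When no rule applies,
$$y_u+y_v\le2+3\varepsilon\ \text{ on }H,\qquad y_u+y_v\ge2-3\varepsilon\ \text{ on }G\setminus H.\tag{1}$$

Consider the potential
$$\Phi=2|H|-\sum_v\frac{\deg_H(v)^2}{2\beta\hat c_v}.$$
An application of either rule changes it by
$$|2-y_u-y_v|-\frac1{2\beta\hat c_u}-\frac1{2\beta\hat c_v}\ge\frac\varepsilon2.$$
The other removals from $H$ number $TP^{O(1)}$, and each lowers $\Phi$ by at most $2$. Since $\Phi$ starts at $0$ and is at most $2T$, the graph $H$ changes $TP^{O(1)}$ times.

It follows that the copies $\hat y$ are reset $TP^{O(1)}/\Delta'$ times. At each reset we scan the at most $\Delta$ incident edges to update a queue of applicable rules. This takes $TKP^{O(1)}$ time in total.

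**Step 3: the output.** Let $G'$ consist of $H$ and all edges of light packs. Its degree is at most $3\beta+\Gamma^{o(1)}\Delta'/\Gamma\le\Delta'$. For $uv\in H$ set
$$x_{uv}=\frac{1-R^{-18}}{\beta\max\{1,\hat y_u,\hat y_v\}},$$
and let $c'_v$ be a lazy copy of $\hat c_v-x(v)$. We output net changes after each input operation, deletions first.

A change of $H$ moves $x$ by $O(1/\beta)$ in total, and a reset of $\hat y$ moves it by $O(1)$. So $c'$ changes $TP^{O(1)}/\Delta'$ times. This proves the cost bound.

Let $g_v=\max\{0,1-y_v\}$. By (1), every $uv\in H$ satisfies
$$\max\{1,y_v\}-\varepsilon\le\max\{1,\hat y_u,\hat y_v\}\le1+|y_v-1|+3\varepsilon.$$
Hence $x(v)/((1-R^{-18})\hat c_v)$ lies between $1-2g_v-O(\varepsilon)$ and $1-g_v+O(\varepsilon)$. As $\varepsilon=o(R^{-18}c_v)$, we get
$$c'_v=\Theta\big((R^{-18}+g_v)c_v\big).\tag{2}$$
Together with the definition of $c'$, this proves item 1.

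Call $u$ *high* if $\hat y_u\ge1+R^{-16}$. The weights $z$ are the star-pack weights, plus weight $R^{-17}/\beta$ on each arc $u\to v$ with $u$ high and $uv\in H$.

A high vertex $u$ gets out-weight between $R^{-17}c_u/2$ and $3R^{-17}$ from these arcs. By (2), this is at least $3c'_u$. The head $v$ of such an arc has $g_v\ge R^{-16}/2$ by (1). It therefore receives at most $R^{-17}c_v=O(c'_v/R)$ from them. Star packs add in-weight at most $\Gamma^{o(1)}R^{-20}c_v=O(c'_v/R)$ and out-weight at most $\Gamma^{o(1)}R^{-14}$. This proves item 2.

For item 3, let $uv\in G\setminus G'$. If an endpoint is high, we are done. Otherwise (1) gives $g_u,g_v\le2R^{-16}$, so $c'=O(R^{-16}c)$ at both endpoints. If a star pack owns $uv$, its centre has $z^{\rm out}\ge R^{-15}c\ge3c'$. If an absorbing pack owns it, then $c'\sigma=O(\Gamma/R)\le1/4$ at both endpoints. ∎

### Iterating the layers

Let $G_1$ be the input graph, and let $c^1\equiv1$. For $j=1,\dots,L-1$, apply Lemma 5 to $(G_j,c^j)$ with
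$$\Delta_j=K^{L+1-j},\qquad R_j=\Gamma^{100^{L-j}},$$
and call the output $(G_{j+1},c^{j+1})$.

Each layer reduces a capacity by a factor of at most $R_j^{19}$. Since $\prod_jR_j^{19}\le P^{1/5}$, the capacities stay in the allowed range. All costs are $tP^{O(L)}$, so the total update time is $tK^{O(1)}$. The last graph $G_L$ has degree at most $K$.

Let $q^j_v$ be the load in layer $j$. From now on, $x,z,q$ denote sums over all layers. Let $s_v=c^L_v$ be the final *slack* of $v$. Since $\prod_{i>j}R_i^{19}\le R_j^{1/5}$, we have $s_v\ge R_j^{-1/5}c^{j+1}_v$. Therefore
$$s_v\ge P^{-1/5},\qquad s_v\ge R_j^{-19}c_v^j,\qquad x(v)+q_v=1-s_v\pm2L\varepsilon,\qquad z^{\rm in}(v)=o(s_v).\tag{3}$$

Call $v$ **safe** if $z^{\rm out}(v)\ge3s_v$. Call a member $v$ of an absorber a **terminal** of that absorber if $s_v\sigma(v)\le1/4$. Applying item 3 to the layer at which an edge is dropped gives the main structural property.

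> **Covering property.** Every edge of the input graph lies in $G_L$, or has a safe endpoint, or joins two terminals on opposite sides of one absorber.

## 5. Resampling and sparsification

A *test system* consists of variables, each holding one $O(\log n)$-bit word, and $n^{O(1)}$ tests. Each test is a predicate on a specified set of variables. The system, apart from the values of its variables, is a deterministic function of the input stream of words read so far. The stream marks *checkpoints*. We assume that at a checkpoint every test would pass w.h.p. under independent uniform values.

A new variable takes the next unused word of a random tape. At a checkpoint, while some test fails, we *resample* a failing test by giving all its variables unused words from the tape.

**Lemma 6.** *W.h.p. over the tape, for all input streams simultaneously, the number of resamplings never exceeds the number of input words read.*

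*Proof.* A first violation is described by a script that interleaves $T$ input words with $T+1$ names of tests, for some $T\ge0$. There are $n^{O(T+1)}$ such scripts.

A fixed script determines which tape position each variable holds at each moment. The $T+1$ named tests read disjoint sets of positions, since the values read by a resampled test are discarded. So they all fail with probability $n^{-\omega(1)\cdot(T+1)}$. Take a union bound over all scripts and all $T$. ∎

Each use of Lemma 6 gets its own tape. Because the lemma covers all streams, the output of one use can be the input of the next.

**Lemma 7.** *Suppose $n^{O(1)}$ items are inserted and deleted. Each has weight at most $P^{-30}$ and uses at most $\Gamma$ resources. The load of a resource is the total weight of the items using it. We can maintain new weights so that every resource of load at most $2$ keeps its load up to $\pm P^{-3}$ and is used by $P^{O(1)}$ items of nonzero new weight. W.h.p., for all sequences simultaneously, the amortized time is $K^{O(1)}$.*

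*Proof.* Let $d=P^{12}$. Split each item according to the binary expansion of its weight, and treat the $O(\log n)$ weight classes separately. We raise each class to weight $d^{-2}$ in $O(L)$ steps.

In one step, all items have the same weight $w<d^{-2}$. Let $\kappa=\min\{K,d^{-2}/w\}$. Each item has a variable that keeps it, with new weight $\kappa w$, with probability $1/\kappa$.

For each resource, arrange its items in groups of exactly $\kappa d$, with at most one smaller group. An insertion or deletion moves at most one other item per resource. The test for a group $S$ requires the number of kept items to be $|S|/\kappa\pm d^{2/3}$. It passes w.h.p. by a Chernoff bound. We put a checkpoint after every input change.

When all tests pass, a load $\Lambda$ changes by at most
$$\Big(\frac{\Lambda}{\kappa dw}+1\Big)d^{2/3}\kappa w\le(\Lambda+1)P^{-4}.$$
Over all classes and steps, the error is at most $P^{-3}$. At the end, a resource of load at most $2$ has at most $3d^2$ items.

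By Lemma 6, an input change causes $O(\Gamma)$ resamplings, amortized, and each takes $KP^{O(1)}$ time. We pass on only the net changes after each checkpoint. A resampled group has $O(d)$ kept items both before and after the checkpoint. So one step multiplies the number of changes by only $P^{O(1)}$. The total amortized time is $KP^{O(L)}$. ∎

Apply Lemma 7 to the edges weighted by $x$, the arcs weighted by $z$, and all absorber paths. A weight change is a deletion followed by an insertion. Switch weights are left unchanged. Choose the resources so that the following quantities are preserved:

- each individual weight;
- each of $x(v)$, $z^{\rm in}(v)$, $z^{\rm out}(v)$ and $q^j_v$;
- the weight of each bundle, and its weight through each interior vertex.

We mark the new weights with a tilde. Then $\tilde x_{uv},\tilde z_{uv}=O(P^{-3})$. The bundle of $(a,b)$ has new weight in $[0.4\omega_{ab},2\omega_{ab}]$. At most $3\omega_{ab}/P$ of this lies on one path or passes through one interior vertex.

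Call the objects of nonzero new weight, together with the cells and switches, the *sparse structure*. Every vertex, cell and bundle is incident to $P^{O(1)}$ of its objects.

## 6. Rounding

### 6.1 Coins and pieces

All coins below are independent. Each vertex $v$ has a fair coin that gives it one of two *colours*. It also has a *port coin*, whose probability of heads is
$$\pi_v=\begin{cases}0&\text{if $v$ is safe},\\ 2s_v&\text{if $v$ is not safe and }s_v\le1/4,\\ 1&\text{otherwise.}\end{cases}$$
A vertex whose port coin is heads is a **port**. Only ports will be allowed to stay unmatched.

A **piece** belongs to an absorber, and hence to a layer. It has a vertex set, its *own* coin, and up to two further coins. It is *drawn* if all its coins are heads. There are three kinds.

**Switches.** Each switch $(a,b)$ is a piece with vertex set $\{a,b\}$. Its only coin has probability equal to its weight.

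The *activators* of a member $v$ of an absorber are the coins of that absorber's switches containing $v$, together with the port coin of $v$ if $v$ is a terminal. Their probabilities sum to at most $(\Gamma+1)/\sigma(v)$.

**Wires.** Take a path of new weight $\tilde w>0$ in the bundle of $(a,b)$, an activator $\xi$ of $a$, and an activator $\xi'$ of $b$. These define a wire whose vertex set is the interior of the path. Its coins are $\xi$, $\xi'$, and an own coin of probability $\Gamma\tilde w/\omega_{ab}$. We omit the wire if its vertex set meets a switch whose coin is $\xi$ or $\xi'$.

**Fillers.** Allowing for the case $\xi=\xi'$, we have
$$\sum_{\xi,\xi'}\Pr[\xi\text{ and }\xi'\text{ are heads}]\le\frac{(\Gamma+1)^2+\Gamma}{\sigma(a)\sigma(b)}\le\frac{\omega_{ab}}\Gamma.$$
So a path of new weight $\tilde w$ yields at most $\tilde w$ drawn wires in expectation. We give it one filler with the same vertex set. The filler's only coin has the probability that brings this expectation to exactly $\tilde w$.

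Let $N_v$ be the number of drawn pieces containing $v$. By construction $\mathbb EN_v=\tilde q_v$. Put $p_v=1-\tilde q_v=1-o(1)$. Note that $N_v$ is independent of the colour and port coin of $v$.

A drawn piece of layer $j$ is **clean** if it is disjoint from every other drawn piece of layers at most $j$. Clean pieces are pairwise disjoint.

**Lemma 8.** *Condition on a set $I$ of $O(1)$ coins being heads.*

*(a) The expected number of drawn pieces with a coin in $I$ is at most $\Gamma^3$.*

*(b) For every $v$ and $j$, the expected number of drawn pieces of layers at most $j$ that contain $v$ and whose own coin is outside $I$ is at most $\nu_j:=\Gamma^5R_j^{-10}$. In particular, $N_v$ has conditional expectation $O(1)$.*

*Proof.* At most $|I|$ pieces have their own coin in $I$. A coin $\xi\in I$ is an activator for $\Gamma^{o(1)}$ pairs of an absorber and a member. For each such member, the opposite parts of the close cells have at most $kh(\Gamma+1)+O(1)$ activators that are heads, in expectation.

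Each pair of activators that are heads yields, in expectation, at most $2\Gamma$ wires with own coin outside $I$. At most $3\Gamma/P$ of these contain $v$. This proves (a), and shows that these wires contribute at most $\Gamma^3/P$ to (b).

Pieces with no coin in $I$ contribute at most $\sum_{i\le j}\tilde q^i_v\le2\Gamma^4R_j^{-10}$ to (b). ∎

Let $C_v$ count the ordered pairs $(W,W')$ of distinct drawn pieces such that $v\in W$, $W'$ meets $W$, and the layer of $W'$ is at most that of $W$. The number of clean pieces containing $v$ lies between $N_v-C_v$ and $N_v$.

Condition on the coins of a piece $W$ being heads. Any other piece whose own coin is among them is disjoint from $W$, by the omission rule. So Lemma 8(b) and (3) give
$$\mathbb EC_v\le\sum_j\tilde q^j_v\,\ell\nu_j\le LP^{-3}+\sum_j\Gamma^{10}R_j^{-20}c^j_v=o(s_v).\tag{4}$$

### 6.2 Tests

For $u$ with $\pi_u<1$, define
$$w_u=\tilde x(u)+\tilde z^{\rm out}(u),\qquad f(u,v)=\frac{\tilde x_{uv}+\tilde z_{uv}}{w_up_v}.$$
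If $\pi_u=1$, put $f(u,\cdot)=0$.

By (3), $\tilde x(u)=p_u-(1\pm o(1))s_u$. Hence $w_u\ge p_u+s_u$ if $u$ is safe, and $w_u\ge p_u-1.1s_u$ otherwise. Together with (4), this shows that whenever $\pi_u<1$,
$$w_u\ge\tfrac12\qquad\text{and}\qquad p_u(1-\pi_u)+\mathbb EC_u\le w_u.\tag{5}$$
In particular, $f=O(P^{-3})$.

Let $\mathrm{port}_u$ be the indicator that $u$ is a port. We use four families of tests.

**(Out)** For each $u$ with $\pi_u<1$ and each colour $\chi$,
$$\sum_{v\text{ of colour }\chi}f(u,v)(1-N_v)\ge\tfrac12-\varepsilon.$$

**(In)** For each $v$ and each colour $\chi$,
$$\sum_{u\text{ of colour }\chi}f(u,v)\big[(1-N_u)(1-\mathrm{port}_u)+C_u\big]\le\tfrac12-2\varepsilon.$$

**(Cell)** Each live cell has at least $\Gamma/5$ clean switches, and at most $\log^2n$ of its terminals are ports.

**(Wire)** For each bundle and each pair $\xi,\xi'$ of activators of its ends: if both are heads, then some wire defined by this bundle and $\xi,\xi'$ is clean.

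**Lemma 9.** *Each test passes w.h.p.*

*Proof.* The left side of (Out) has mean $1/2$. By (5) and (3), the left side of (In) has mean at most
$$\frac{\tilde x(v)+\tilde z^{\rm in}(v)}{2p_v}\le\frac12-\frac{s_v}4\le\frac12-3\varepsilon.$$

Each left side is a signed sum of at most five polynomials in the coins. These have nonnegative coefficients, degree at most $7$, and mean $O(1)$. A term corresponds to a vertex and up to two pieces, the first containing the vertex and the second meeting the first. Its coefficient is $O(P^{-3})$.

Fix a nonempty set $I$ of at most seven coins. A term contributing to $\partial_I$ involves one of the $O(1)$ vertices with a coin in $I$, or a piece with a coin in $I$. Lemma 8(a) bounds the expected number of such drawn pieces by $\Gamma^3$. Given one object of the term, Lemma 8(b) leaves $O(\ell^2)$ choices for the rest in expectation. Here we also condition on the coins of the pieces already chosen. Thus $E'=O(P^{-3}\Gamma^3\ell^2)$. By Fact C, each polynomial is w.h.p. within $o(\varepsilon)$ of its mean. This settles (Out) and (In).

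The expected number of terminals of a cell that are ports is at most $1$. A Chernoff bound gives the second half of (Cell).

For the remaining claims, let $\mathcal F$ be either the switches of one cell or the wires in one (Wire) test. In the second case, fix $\xi,\xi'$ to be heads. Let $j$ be the layer. The pieces of $\mathcal F$ are now drawn independently, and their expected number lies in $[\Gamma/3,2\Gamma]$. (Omitted wires reduce this number by at most $6\Gamma/P$.) So w.h.p. at least $\Gamma/4$ are drawn.

Let $Z$ count the pairs of a drawn piece of $\mathcal F$ and a different drawn piece, of layer at most $j$, that meets it. Condition on any $O(1)$ further coins being heads, and split the pairs into two groups.

- There are $O(1)$ possible second pieces whose own coin is fixed. By Lemma 8(b), they contribute $O(\ell)$ to the expectation of $Z$.
- By Lemma 8(b) again, all other pairs contribute at most $(2\Gamma+O(1))\ell\nu_j\le1$.

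Hence $E,E'=O(\ell)$ for $Z$. By Fact C, w.h.p. $Z\le\ell\,\mathrm{polylog}\,n=o(\Gamma)$. So at least $\Gamma/5$ pieces of $\mathcal F$ are clean. ∎

Now apply Lemma 6. Each coin is a variable whose word is compared with the coin's current probability. The input stream lists the net changes to the sparse structure, the slacks and the set of safe vertices, deletions first. There is a checkpoint at the end of each graph update. The stream has length $tK^{O(1)}$.

The incidence graph on vertices, nonzero edges and arcs, cells, bundles, pieces and coins has degree $P^{O(1)}$. Each test is determined by a ball of constant radius in this graph. So an input change or a resampling affects $P^{O(1)}$ pieces and tests, and we recompute them directly. We therefore keep all tests satisfied in total time $tK^{O(1)}$.

## 7. The matching

A vertex is *occupied* if it lies in a clean piece, and *available* otherwise. It is *forced* if it is available and not a port. We maintain the matching in three stages.

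### Stage 1: matching all forced vertices

We maintain a matching $M_1$ that covers every forced vertex. Its edges join available vertices of opposite colours. After an update, we drop the edges of $M_1$ that have become invalid. We then repair each unmatched forced vertex $u_0$ by a random walk.

From $u_i$, choose an available vertex $v_i$ of the opposite colour with probability proportional to $f(u_i,v_i)$. Stop if $v_i$ is unmatched or its mate is not forced. Otherwise let $u_{i+1}$ be its mate.

The indicator that $v$ is available is at least $1-N_v$. So by (Out), each normalizing sum is at least $1/2-\varepsilon$. The indicator that $u$ is forced is at most the bracket in (In). Hence the transition probabilities into any one vertex $v$, summed over forced vertices $u$, total at most
$$\frac{1/2-2\varepsilon}{1/2-\varepsilon}\le1-2\varepsilon.$$
Distinct vertices have distinct mates, so by induction $\max_u\Pr[u_i=u]\le(1-2\varepsilon)^i$. Whatever the current state, the walk therefore stops within $P\log^2n$ steps w.h.p. If it does not, we try again.

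When the walk stops, erase its loops. All $u_i$ have one colour and all $v_i$ the other, so the result is a simple alternating path. Flipping it matches $u_0$ and unmatches no forced vertex.

The walks use a separate tape. Fix the other tapes, assumed good, and fix a sequence of $t$ updates. Each deleted edge or change of a vertex's status creates $O(1)$ repairs. So there are at most $S=tK^{O(1)}$ repairs, where we take $S\ge t$. The probability that at least $S$ of the first $2S$ attempts fail is at most $4^Sn^{-\omega(1)\cdot S}$. Take a union bound over the $n^{O(t)}$ sequences and over $t$. It shows that w.h.p. this stage takes time $tK^{O(1)}$ on all sequences simultaneously.

### Stage 2: pairing the remaining vertices

Let $U$ be the set of available vertices not covered by $M_1$. All of them are ports. Form an auxiliary graph on $U$ with two kinds of edges:

- the edges of $G_L[U]$;
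- a *virtual* edge between any two terminals on opposite sides of the same absorber, labelled with that absorber.

We maintain a maximal matching $M_2$ of this graph. For each side of each absorber, keep a list of its terminals in $U$ that are unmatched in $M_2$. When a vertex enters $U$, loses its mate, or gains auxiliary edges, it looks for an unmatched neighbour. It scans its at most $K$ edges in $G_L$ and checks one list for each of its $\Gamma^{o(1)}$ absorbers. Each change thus costs $K^{O(1)}$.

### Stage 3: absorbing the virtual edges

Let $ab\in M_2$ be a virtual edge, with $a\in A$ and $b\in B$ in its absorber. Request a walk $\alpha_0,\dots,\alpha_p$ from the cell of $a$ to the cell of $b$. By (Cell), the hypothesis of Lemma 3(b) holds.

Each cell has $\Gamma^{o(1)}$ visits and at least $\Gamma/5$ clean switches. So we can reserve a distinct clean switch $(a_i,b_i)$ of $\alpha_i$ for each visit. Form the *links*
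$$(a,b_0),\ (a_0,b_1),\ \dots,\ (a_{p-1},b_p),\ (a_p,b).$$
Every unreserved clean switch $(a',b')$ forms the link $(a',b')$. Each end of a virtual edge of $M_2$, and each vertex of a clean switch, is now in exactly one link.

Every link has a bundle, and both of its ends have an activator that is heads. By (Wire), the bundle has a clean wire. Choose one, and take the perfect matching of its whole path, including the two ends. For every other clean wire, and for every clean filler, take the perfect matching of the interior of its path. These matchings exist because the paths have odd length.

Clean pieces are pairwise disjoint and avoid $U$. So the chosen edges form a matching $M_3$ of the input graph. It covers exactly the occupied vertices and the ends of the virtual edges of $M_2$.

To update $M_3$, first withdraw the requests that have ended, and those that visit a cell that died or whose clean switches changed. Then issue the current requests that have no walk, and reselect wires for the affected links. By Lemma 3(b) and sparsity, this costs $P^{O(1)}$ per changed piece, cell or edge of $M_2$.

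### Proof of Theorem 1

We output the union $M$ of $M_1$, the non-virtual edges of $M_2$, and $M_3$. This is a matching of the input graph.

Suppose an edge $uv$ has both endpoints unmatched in $M$. Then $u$ and $v$ lie in $U$ and are unmatched in $M_2$. They are ports, so neither is safe. By the covering property, $uv$ lies in $G_L$ or joins terminals on opposite sides of one absorber. In both cases $u$ and $v$ are adjacent in the auxiliary graph. This contradicts the maximality of $M_2$, so $M$ is maximal.

Initialization takes $nK^{O(1)}$ time. The string $r$ consists of $O(L\log n)$ independent tapes, and w.h.p. all of them are good. In that case every stage runs in time $tK^{O(1)}$ on every update sequence.

If the algorithm ever exceeds this time bound, it switches to the trivial algorithm that scans neighbourhoods. It is therefore correct for every $r$. Between restarts it reads at most $n^2K^{O(1)}=n^{2+o(1)}$ random bits, and it reuses them after each restart. Since $K=n^{O(1/\log\log n)}$, the theorem follows. ∎

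## References

1. M. Arar, S. Chechik, S. Cohen, C. Stein, D. Wajc. Dynamic matching: reducing integral algorithms to approximately-maximal fractional algorithms. ICALP 2018.
2. S. Bhattacharya, M. Henzinger, D. Nanongkai. New deterministic approximation algorithms for fully dynamic matching. STOC 2016.
3. D. Wajc. Rounding dynamic matchings against an adaptive adversary. STOC 2020.
4. P. Kiss. Deterministic dynamic matching in worst-case update time. ITCS 2022.
5. S. Baswana, M. Gupta, S. Sen. Fully dynamic maximal matching in $O(\log n)$ update time. FOCS 2011.
6. S. Solomon. Fully dynamic maximal matching in constant update time. FOCS 2016.
7. A. Bernstein, S. Forster, M. Henzinger. A deamortization approach for dynamic spanner and dynamic maximal matching. SODA 2019.
8. O. Neiman, S. Solomon. Simple deterministic algorithms for fully dynamic maximal matching. STOC 2013.
9. A. Bernstein, S. Bhattacharya, P. Kiss, T. Saranurak. Deterministic dynamic maximal matching in sublinear update time. STOC 2025.
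10. J. Chuzhoy, S. Khanna, J. Song. A faster deterministic algorithm for fully dynamic maximal matching. STOC 2026. arXiv:2605.00797.
11. A. Bernstein, S. Bhattacharya, N. Fischer, P. Kiss, T. Saranurak. Separations between oblivious and adaptive adversaries for natural dynamic graph problems. SODA 2026.
12. V. Rödl, A. Ruciński, E. Szemerédi. A Dirac-type theorem for 3-uniform hypergraphs. Combin. Probab. Comput., 2006.
13. R. Montgomery. Spanning trees in random graphs. Adv. Math., 2019.
14. J. Bentley, J. Saxe. Decomposable searching problems I. J. Algorithms, 1980.
15. A. Bernstein, C. Stein. Fully dynamic matching in bipartite graphs. ICALP 2015.
16. J. Chuzhoy, T. Saranurak. Deterministic algorithms for decremental shortest paths via layered core decomposition. SODA 2021.
17. J. Chuzhoy, M. Parter. Fully dynamic algorithms for graph spanners via low-diameter router decomposition. SODA 2025.
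18. R. Moser, G. Tardos. A constructive proof of the general Lovász Local Lemma. J. ACM, 2010.
19. B. Haeupler, S. Mitrović, S. Ramachandran, W.-H. Sheu, R. Tarjan. Dynamic construction of the Lovász Local Lemma. arXiv:2604.20836.
20. S. Assadi, H. Yazdanyar. Fully dynamic algorithms for coloring triangle-free graphs. arXiv:2604.20648.
21. A. Goel, M. Kapralov, S. Khanna. Perfect matchings in $O(n\log n)$ time in regular bipartite graphs. STOC 2010.
22. J. Li, T. Saranurak. Deterministic weighted expander decomposition in almost-linear time. arXiv:2106.01567.
23. R. Kyng, S. Meierhans, M. Probst Gutenberg. A dynamic shortest paths toolbox: low-congestion vertex sparsifiers and their applications. STOC 2024. arXiv:2311.06402.
24. J. H. Kim, V. H. Vu. Concentration of multivariate polynomials and its applications. Combinatorica, 2000.
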